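\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[Finite type invariants and symmetries of the Torelli group]
{Finite type 3-manifold invariants and symmetries of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using symmetries of the lower central series of the Torelli group we prove
two results.
(a) Finite type invariants, with values in arbitrary abelian groups, do not
classify closed oriented 3-manifolds. There are arbitrarily large sets of
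pairwise non-homeomorphic manifolds that are $Y_k$-equivalent for every $k$.
They occur among lens spaces, and among irreducible manifolds with any
prescribed linking form and any prescribed positive first Betti number. They
come from periodic mapping classes that are not conjugate, but become conjugate
modulo every term of the lower central series of the Torelli group.
(b) In odd degree and large genus, the symplectic invariant part of the graded
Torelli Lie algebra maps onto the space of connected trivalent graphs. This
answers the question of Garoufalidis and Levine. The classification problem for
integral homology spheres remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Finite type invariants of integral homology 3-spheres were introduced by
Ohtsuki \cite{Oh}. Garoufalidis and Levine \cite{GL} related them to the lower
central series of the Torelli group. Goussarov \cite{Go} and Habiro \cite{Ha}
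then extended the theory to all 3-manifolds and to arbitrary coefficients.

This paper concerns two questions about that theory. The first is whether
finite type invariants determine a 3-manifold. The second, with which
\cite{GL} ends, is whether they can be realized on a part of the Torelli group
that is singled out by symmetry alone. We show that:
\begin{itemize}
\item finite type invariants do not determine closed 3-manifolds, not even
those with the homology of $S^1\times S^2$;
\item every connected trivalent graph of odd degree is realized by a symplectic
invariant class in the graded Torelli Lie algebra.
\end{itemize}
The first result uses finite symmetries of a surface, and the second uses the
symplectic group.

\subsection{Surgery equivalence and the Torelli group}

Unless a boundary is mentioned, 3-manifolds are closed, connected and oriented.
Write $\Gamma_g$ and $\T_g$ for the mapping class group and the Torelli group
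of a closed surface of genus $g$. Write $\Gamma_{g,1}$ and $\T_{g,1}$ for those
of a surface $\Sigma_{g,1}$ with one boundary component. The lower central
series of a group $P$ is $P=\gamma_1P\supset\gamma_2P\supset\cdots$.

Given an embedding $\Sigma_{g,1}\hookrightarrow M$ and $h\in\T_{g,1}$, let
$M_h$ be obtained by cutting $M$ along the surface and regluing by $h$. The
moves $M\mapsto M_h$ with $h\in\gamma_k\T_{g,1}$ generate the relation of
\emph{$Y_k$-equivalence}. This agrees with the definition by claspers
\cite{Ha,M1}. Two manifolds are $Y_1$-equivalent exactly when they have
isomorphic first homology and linking forms \cite{Mat}. An invariant of degree
at most $d$ in the sense of Goussarov and Habiro, with values in any abelian
group, is constant on $Y_{d+1}$-equivalence classes \cite{Go,Ha,M1}.

We call two manifolds \emph{$Y_\infty$-equivalent} if they are
$Y_k$-equivalent for every $k$. No finite type invariant distinguishes two such
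manifolds.

\subsection{The role of the Casson invariant}

Let $\A_m$ be the rational vector space spanned by vertex-oriented trivalent
graphs with $2m$ vertices, modulo the $AS$ and $IHX$ relations. Let
$\A_m^{conn}$ be the span of the connected graphs. The space $\A_m$ is the
$m$th nonzero graded quotient of Ohtsuki's filtration of homology spheres
\cite{Le}. Put
\[
\G_n\T_g=(\gamma_n\T_g/\gamma_{n+1}\T_g)\otimes\Q .
\]
For a genus $g$ Heegaard surface $f$ in a homology sphere $M$, sending $h$ to
the class of $M-M_h$ gives the linear map
\[
D_{f,m}\colon \G_{2m}\T_g\longrightarrow \A_m^{conn}
\]
of \cite{GL}. Its restriction $D_m$ to the invariants of the symplectic group
does not depend on $f$.

For $m=1$ this restriction is, up to a scalar, Morita's core of the Casson
invariant \cite{Mo}, and it is onto. For even $m$ it is zero, because reversing
the orientation of $M$ replaces $D_{f,m}$ by $(-1)^{m+1}D_{f,m}$ \cite{GL}.
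Question~1 of \cite{GL} asks whether $D_m$ is stably onto for every odd $m$.

\subsection{Statement of the results}

Let $l\ge3$. Call an integer $q$ \emph{locally trivial modulo $l$} if
$q\equiv\pm1$ modulo each prime power dividing $l$, where the sign may depend
on the prime. Such a $q$ satisfies $q^2\equiv1\pmod l$. If $l$ is a product of
$r$ distinct odd primes, there are $2^{r-1}$ locally trivial residues up to
sign.

\begin{theorem}\label{thm.main}
Finite type invariants do not classify closed oriented 3-manifolds. More
precisely:
\begin{itemize}
\item[(a)] The lens spaces $L(l^2,lq+1)$, with $q$ locally trivial modulo $l$,
are all $Y_\infty$-equivalent. Two of them are homeomorphic only if their
values of $q$ agree up to sign modulo $l$.
\item[(b)] Let $M_0$ be any 3-manifold and $n$ any positive integer. There are
$n$ irreducible 3-manifolds, with the homology and linking form of
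$M_0\,\#\,(S^1\times S^2)$, that are $Y_\infty$-equivalent and have pairwise
non-isomorphic fundamental groups.
\end{itemize}
\end{theorem}

The first pair in (a) is $L(144,13)$ and $L(144,61)$. By (b), the invariants
are incomplete in every $Y_1$-equivalence class with positive first Betti
number. The mechanism is visible in the mapping class group.

\begin{theorem}\label{thm.conj}
Let $\rho\in\Gamma_l$ be the rotation through $2\pi/l$ of a sphere with $l$
handles placed evenly along its equator. Suppose that $q$ is locally trivial
modulo $l$ and $q\not\equiv\pm1\pmod l$. Then $\rho$ and $\rho^q$ are not
conjugate in $\Gamma_l$, but they are conjugate in $\Gamma_l/\gamma_k\T_l$ for
every $k$.
\end{theorem}

Quantum invariants of integral homology spheres are determined by their finite
type invariants \cite{Ha2}. This fails for rational homology spheres.

\begin{corollary}\label{cor.quantum}
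There are $Y_\infty$-equivalent rational homology spheres whose $SO(3)$ quantum
invariants at a primitive $15$th root of unity differ.
\end{corollary}

Finally we answer the question of \cite{GL}, together with its analogue in even
degree. Let $H$ be the first rational homology of the surface.

\begin{theorem}\label{thm.GL}
Fix $m\ge1$. For all sufficiently large $g$ and every genus $g$ Heegaard
surface $f$ in a homology sphere:
\begin{itemize}
\item[(a)] if $m$ is odd, then
$D_m\colon(\G_{2m}\T_g)^{Sp}\to\A_m^{conn}$ is onto;
\item[(b)] if $m$ is even, then $D_{f,m}$ maps the isotypic component of the
adjoint representation $S^2H$ onto $\A_m^{conn}$.
\end{itemize}
\end{theorem}

\subsection{Plan of the proof}

Section \ref{sec.pre} proves a local-to-global lemma for conjugacy and collects
the results that we quote. Section \ref{sec.proofs} contains the proofs.

For Theorems \ref{thm.main} and \ref{thm.conj}, the point is that a finite
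nilpotent group is a product of $p$-groups. One may therefore turn a sphere
upside down at some primes and leave it alone at the others.

For Theorem \ref{thm.GL}, we compute the leading term in $g$ of $D_m$ on
explicit invariant classes. This term is nonzero for graphs having a spanning
tree of the kind that occurs in the theory of maximum genus embeddings. We show
that such graphs span $\A_m^{conn}$.

Section \ref{sec.dis} compares the results with earlier work, and Section
\ref{sec.epil} states what remains open.

\section{Preliminaries}\label{sec.pre}

\subsection{Generalities in group theory}

We use three classical theorems.
\begin{itemize}
\item (Schur--Zassenhaus.) If a finite group has a normal $p$-subgroup $C$ of
index prime to $p$, then any two complements to $C$ are conjugate by an element
of $C$.
\item (Remeslennikov, Formanek \cite{Re,Fo}.) Two elements of a polycyclic
group are conjugate if they are conjugate in every finite quotient.
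\item (P.~Hall \cite{Hal}.) If $N$ is a nilpotent normal subgroup of $E$ and
$E/[N,N]$ is nilpotent, then $E$ is nilpotent.
\end{itemize}

Suppose that $\alpha^l=1$ and that $p$ is prime. Write $l=p^sl'$ with
$p\nmid l'$, and choose $e\equiv1\pmod{p^s}$ with $e\equiv0\pmod{l'}$. The
\emph{$p$-part} of $\alpha$ is $\alpha_p=\alpha^e$. We put
$\alpha'=\alpha^{1-e}$, so that $\alpha=\alpha_p\alpha'$ and $\alpha'$ has
order prime to $p$.

\begin{lemma}\label{lem.local}
Let $P$ be a finitely generated normal subgroup of a group $E$. Let
$\alpha,\beta\in E$ satisfy $\alpha^l=\beta^l=1$ and $\alpha P=\beta P$. Assume
that for each prime $p$ dividing $l$, the elements $\alpha_p$ and $\beta_p$ are
conjugate by an element of $P$. Then $\alpha$ and $\beta$ are conjugate in
$E/\gamma_cP$ for every $c$.
\end{lemma}

\begin{proof}
Replace $E$ by $P\langle\alpha\rangle$. Then $E/\gamma_cP$ is polycyclic, so it
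suffices to prove conjugacy in its finite quotients. Each of these is a
quotient of some $E/K$, where $K$ is normal of finite index and
$\gamma_cP\subset K\subset P$. The hypotheses pass to $E/K$. We may therefore
assume that $P$ is finite and nilpotent. We show that $\alpha$ and $\beta$ are
then conjugate by an element of $P$.

Suppose first that $P$ is a $p$-group. After conjugating $\beta$ by an element
of $P$, we have $\beta_p=\alpha_p$; if $p\nmid l$, both are trivial. Let $C$ be
the centralizer of $\alpha_p$ in $P$. Both $\alpha'$ and $\beta'$ commute with
$\alpha_p$, and they agree modulo $P$. Hence they normalize $C$ and agree
modulo $C$. The groups $\langle\alpha'\rangle$ and $\langle\beta'\rangle$ are
thus complements to $C$ in $C\langle\alpha'\rangle$.

Choose $n\in C$ with $n^{-1}\langle\beta'\rangle n=\langle\alpha'\rangle$.
Comparing cosets of $C$ gives $n^{-1}\beta'n=\alpha'$. Since $n$ centralizes
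$\alpha_p=\beta_p$, we obtain $n^{-1}\beta n=\alpha$.

In general $P$ is the product of its Sylow subgroups $P_p$, each of which is
normal in $E$. Apply the previous case to $E/\prod_{r\ne p}P_r$ to obtain
$n_p\in P_p$, and put $n=\prod_pn_p$. The element $n^{-1}\beta n\alpha^{-1}$
lies in $P$ and has trivial component in every $P_p$. So it is trivial.
\end{proof}

Conjugacy of complements is studied prime by prime in a similar way by Losey
and Stonehewer \cite{LS}.

\subsection{Johnson's homomorphism and planar surfaces}

Let $g\ge3$ and $H_\Z=H_1(\Sigma_{g,1};\Z)$. By Johnson's theorem \cite{Jo},
the abelianization of $\T_{g,1}$ embeds equivariantly in
$\Lambda^3H_\Z\oplus V$. Here $V$ is a finite vector space over $\Z/2$ on which
$\Gamma_{g,1}$ acts through $Sp_{2g}(\Z/2)$. The first component is the Johnson
homomorphism $\tau$, which induces an isomorphism
$H_1(\T_{g,1};\Q)\cong\Lambda^3H$.

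\begin{lemma}\label{lem.planar}
Let $F\subset\Sigma_{g,1}$ be a compact connected planar subsurface, with
$g\ge3$. Let $P$ be its mapping class group relative to the boundary. For every
$k$ there is a $c$ such that the image of $\gamma_cP$ in $\Gamma_{g,1}$ lies in
$\gamma_k\T_{g,1}$.
\end{lemma}

\begin{proof}
Let $E\subset\Gamma_{g,1}$ be generated by $\T_{g,1}$ and the image of $P$. The
group $P$ is generated by Dehn twists along curves in $F$, and the classes of
these curves span an isotropic subgroup $L\subset H_\Z$. Thus every $\phi\in E$
satisfies
\[
(\phi-1)H_\Z\subset L,\qquad (\phi-1)L=0 .
\]
It follows that $E/\T_{g,1}$ is abelian and that $E$ acts nilpotently on
$\Lambda^3H_\Z$. It also follows that the image of $E$ in $Sp_{2g}(\Z/2)$ is a
$2$-group, so $E$ acts nilpotently on $V$.

Therefore $E/\gamma_2\T_{g,1}$ is nilpotent. By Hall's theorem, so is
$E/\gamma_k\T_{g,1}$.
\end{proof}

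\subsection{A review of finite type invariants of homology spheres}

Fix a Heegaard surface $f$ of genus $g\ge3$ in a homology sphere $M$, and
remove a disk from it to obtain $\Sigma_{g,1}$. Regluing by a product
$h_1\cdots h_{2m}$ is the same as regluing by $h_1,\dots,h_{2m}$ along
successive parallel copies of the surface.

For $u,v\in H$, let $\lk(u,v)$ be the linking number of $u$, placed on an
earlier copy, with $v$, placed on a later copy. The two sides of the surface
determine complementary Lagrangians of $H$. They have bases $a_1,\dots,a_g$ and
$b_1,\dots,b_g$ with
\begin{equation}\label{eq.lk}
\lk(a_i,b_j)=\delta_{ij},\qquad
\lk(a_i,a_j)=\lk(b_i,b_j)=\lk(b_i,a_j)=0 .
\end{equation}
The tensor $\sum_i(a_i\otimes b_i-b_i\otimes a_i)$ is, up to sign, dual to the
intersection form, so it is $Sp$-invariant.

Following \cite{GL}, let $C\colon(\Lambda^3H)^{\otimes2m}\to\A_m$ send
$\tau(h_1)\otimes\cdots\otimes\tau(h_{2m})$ to the class of the alternating sum
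of manifolds given by $(1-h_1)\cdots(1-h_{2m})$.

We quote a formula for $C$. Draw $x_i=u_{i1}\wedge u_{i2}\wedge u_{i3}$ as a
tripod with labeled legs. Let $\pi$ range over the perfect matchings of the
$6m$ legs that never match two legs of one tripod, and let $G_\pi$ be the graph
obtained by joining matched legs. Then
\begin{equation}\label{eq.C}
C(x_1\otimes\cdots\otimes x_{2m})
=c_m\sum_\pi\Big(\prod_{(u,v)\in\pi}\lk(u,v)\Big)G_\pi .
\end{equation}
Here $c_m$ is a nonzero constant, and in each pair $u$ is the label on the
earlier tripod.

Equation \eqref{eq.C} is the splitting formula for the LMO invariant \cite{M2};
see also \cite{GGP,HM}. It is applied to the $2m$ parallel layers
$\Sigma_{g,1}\times I$, each replaced by the mapping cylinder of $h_i$. The
triple cup product tensor of this replacement is $\pm\tau(h_i)$, and the
leading term of the LMO invariant inverts, up to sign, the map from graphs to
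manifolds \cite{Le}.

Iterated commutators define an $Sp$-equivariant map
\[
\kappa\colon(\Lambda^3H)^{\otimes2m}\to\G_{2m}\T_g,\qquad
x_1\otimes\cdots\otimes x_{2m}\mapsto[\cdots[[x_1,x_2],x_3],\dots,x_{2m}].
\]
Expanding commutators in the group ring, as in \cite{GL}, gives
\begin{equation}\label{eq.D}
D_{f,m}\,\kappa(x_1\otimes\cdots\otimes x_{2m})
=-\,C\big([\cdots[[x_1,x_2],x_3],\dots,x_{2m}]\big),
\end{equation}
where the brackets on the right are taken in the tensor algebra.

\subsection{Trivalent graphs and spanning trees}

A graph with a bridge is zero in $\A_m$. The \emph{vertex sum} $G*G'$ of two
connected bridgeless trivalent graphs is formed by deleting one vertex from
each and joining the loose ends in three pairs. Vogel \cite{Vo} proved that,
with the natural sign convention, the class of $G*G'$ is independent of all
choices. This operation makes $\bigoplus_m\A_m^{conn}$ a commutative
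associative algebra, his algebra $\Lambda$. The unit is the theta graph
$\Theta$.

For a connected graph $G$, let $\xi(G)$ be the minimum, over spanning trees
$T$, of the number of components of $G-E(T)$ that have an odd number of edges.
This is the invariant by which Xuong \cite{Xu} computed the maximum genus of
$G$. Nebesk\'y's theorem \cite{Ne} states that
\begin{equation}\label{eq.neb}
\xi(G)=\max_{A\subset E(G)}\big(c(G-A)+o(G-A)-|A|-1\big).
\end{equation}
Here $c$ counts components, and $o$ counts components with odd first Betti
number.

\section{Proofs}\label{sec.proofs}

\subsection{Proof of Theorem \ref{thm.conj}}

Let $F$ be the round sphere with $l$ equal small open disks removed, centered
at evenly spaced points of the equator. Label the boundary circles cyclically
by $\Z/l$. Let $\rho$ be the rotation of $F$ through $2\pi/l$ about the polar
axis. Parametrize the boundary circles by angle, so that $\rho$ respects the
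parametrizations.

Let $B$ be the group of isotopy classes of orientation preserving
diffeomorphisms of $F$ that permute the boundary circles and respect their
parametrizations. The kernel $P$ of the action of $B$ on $\Z/l$ is the mapping
class group of $F$ relative to its boundary. It is finitely generated. The
element $\rho\in B$ has order $l$ and acts by $j\mapsto j+1$.

\begin{proposition}\label{prop.rot}
If $q$ is locally trivial modulo $l$, then $\rho$ and $\rho^q$ are conjugate in
$B/\gamma_cP$ for every $c$.
\end{proposition}

\begin{proof}
\emph{Step 1. There is an $\iota\in B$ that acts by $j\mapsto-j$ and satisfies
$\iota^{-1}\rho\iota=\rho^{-1}$.}

Take the half turn of the sphere about the axis through the center of disk $0$.
It preserves orientation, conjugates $\rho$ to $\rho^{-1}$, and sends disk $j$
to disk $-j$. It shifts all boundary parametrizations by the same angle. Undo
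this shift by the same fractional twist in a collar of each boundary circle.
This correction commutes with $\rho$, so the composite has the required
properties.

\smallskip
\emph{Step 2. Let $\sigma$ be a power of $\rho$. Every permutation of $\Z/l$
that commutes with the action of $\sigma$ is induced by an element of $B$ that
commutes with $\sigma$.}

The group $\langle\sigma\rangle$ acts freely on the sphere minus its poles, and
on the set of disks. Choose one disk from each orbit. The space of tuples of
framed points of this open annulus lying in distinct
$\langle\sigma\rangle$-orbits is connected. We can therefore move the chosen
disks, with their parametrizations, to their prescribed images while keeping
all their translates disjoint. Extend this motion to a $\sigma$-equivariant
isotopy of the sphere. Its final map is the required element.

\smallskip
\emph{Step 3. The local conjugations.}

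Let $\mu$ be the permutation $j\mapsto qj$. Let $p^s$ be the exact power of a
prime $p$ dividing $l$. We find $u_p\in B$ that induces $\mu$ and satisfies
\begin{equation}\label{eq.up}
u_p^{-1}\rho_p^{\,q}\,u_p=\rho_p .
\end{equation}
The element $\rho_p$ acts on $\Z/l$ as translation by an element of order
$p^s$.

If $q\equiv1\pmod{p^s}$, then $\rho_p^{\,q}=\rho_p$, and $\mu$ commutes with
this translation. Step 2 provides $u_p$.

If $q\equiv-1\pmod{p^s}$, then $\rho_p^{\,q}=\rho_p^{-1}$, and the permutation
$j\mapsto-qj$ commutes with the translation. By Step 2 this permutation is
induced by some $w$ commuting with $\rho_p$. Then $u_p=\iota w$ induces $\mu$
and satisfies \eqref{eq.up}.

\smallskip
\emph{Step 4. Conclusion.}

Fix any $u\in B$ inducing $\mu$, and put $\alpha=\rho$ and
$\beta=u^{-1}\rho^qu$. Both elements have order $l$ and act by $j\mapsto j+1$.
For each prime $p$ dividing $l$, the element $n_p=u^{-1}u_p$ lies in $P$, and
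\eqref{eq.up} says that $n_p^{-1}\beta_pn_p=\alpha_p$. Now apply
Lemma~\ref{lem.local}.
\end{proof}

To prove Theorem \ref{thm.conj}, attach a copy of a fixed one-holed torus to
each boundary circle of $F$. Extending diffeomorphisms by permuting the copies
gives a homomorphism $B\to\Gamma_l$. Every simple closed curve in $F$ separates
the closed surface, so $P$ maps into $\T_l$ and $\gamma_kP$ maps into
$\gamma_k\T_l$. Proposition \ref{prop.rot} now gives the conjugacy in
$\Gamma_l/\gamma_k\T_l$.

On the other hand, $\rho^q$ has exactly two fixed points, with rotation angles
$\pm2\pi q/l$. By Nielsen's classification of periodic maps, these angles are
invariants of its conjugacy class in $\Gamma_l$. So $\rho^q$ is conjugate to
$\rho$ only if $q\equiv\pm1\pmod l$. \qed

\subsection{Proof of Theorem \ref{thm.main} and its corollary}

Suppose that $\phi\in B$ permutes the boundary circles of $F$ in a single
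cycle. Its mapping torus $X_\phi$ has one boundary torus. This torus has a
preferred basis: the \emph{meridian} is a boundary circle of $F$, and the
\emph{longitude} is the closed orbit of a boundary point under the suspension
flow. Conjugate elements of $B$ have mapping tori that are diffeomorphic by a
map preserving the orientation and this basis.

Fix a compact oriented 3-manifold $Q$ with torus boundary, and an orientation
reversing gluing of $\partial Q$ to $\partial X_\phi$ specified in terms of the
preferred basis. Put $M(\phi)=X_\phi\cup Q$.

\begin{proposition}\label{prop.glue}
If $q$ is locally trivial modulo $l$, then $M(\rho)$ and $M(\rho^q)$ are
$Y_\infty$-equivalent, for every choice of $Q$ and of the gluing.
\end{proposition}

\begin{proof}
We may assume that $q\not\equiv\pm1\pmod l$, since otherwise $\rho^q$ is
conjugate to $\rho$ in $B$. In particular $l\ge12$.

Thicken a fiber $F\subset X_\rho$ to a handlebody $F\times[0,1]\subset
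M(\rho)$. Remove from its boundary a disk in $F\times\{0\}$. This leaves a
surface $\Sigma_{l-1,1}$ containing $F=F\times\{1\}$.

Given $k$, choose $c$ as in Lemma \ref{lem.planar}. By Proposition
\ref{prop.rot}, $\rho^q$ is conjugate in $B$ to $\rho\psi$ for some
$\psi\in\gamma_cP$. Hence $M(\rho^q)\cong M(\rho\psi)$. The latter manifold is
obtained from $M(\rho)$ by cutting along $F$ and regluing by $\psi^{\pm1}$,
the sign depending on conventions. Equivalently, it is obtained by regluing
along $\Sigma_{l-1,1}$ by the extension of $\psi^{\pm1}$ by the identity. This
extension lies in $\gamma_k\T_{l-1,1}$.
\end{proof}

It remains to identify the manifolds. The mapping torus of a rotation of the
whole sphere is $S^2\times S^1$. It has a Heegaard torus
$(\text{equator})\times S^1$ with basis $x,y$, where $x$ is the equator and
bounds a disk on both sides. The manifold $X_{\rho^q}$ is the exterior of the
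curve
\[
K_q=qx+ly
\]
on this torus. It is Seifert fibered over a disk, with two exceptional fibers
of multiplicity $l$. Its longitude is a regular fiber, and is the framing of
$K_q$ given by the Heegaard torus.

Filling along the longitude attaches a $2$-handle along $K_q$ to each solid
torus of the splitting. The result is
\begin{equation}\label{eq.sum}
L(l,q)\,\#\,L(l,-q).
\end{equation}

\smallskip
\emph{Proof of part} (a).
Surgery on $K_q$ with coefficient $\pm1$, relative to the longitude, changes
the gluing of the two solid tori by a Dehn twist along $K_q$. The intersection
number of $x$ and $K_q$ is $l$. So for one choice of sign, independent of $q$,
the meridians of the two solid tori become
\[
x\qquad\text{and}\qquad x+lK_q=(lq+1)x+l^2y .
\]
The resulting manifold is $L(l^2,lq+1)$, with an orientation convention that
does not depend on $q$. Proposition \ref{prop.glue} shows that these lens
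spaces are $Y_\infty$-equivalent.

Two of them, with parameters $q$ and $q'$, are homeomorphic only if
\[
lq'+1\equiv\pm(lq+1)^{\pm1}\pmod{l^2}.
\]
Reduction modulo $l$ excludes the first minus sign. Since
$(lq+1)^{-1}\equiv1-lq$, we get $q'\equiv\pm q\pmod l$.

\smallskip
\emph{Proof of part} (b).
By Myers's theorem \cite{My} and hyperbolization, $M_0$ contains a
null-homotopic knot $J$ with hyperbolic exterior $Q$. Glue the preferred
longitude of $J$ to the meridian of $X_{\rho^q}$, and the meridian of $J$ to
the longitude of $X_{\rho^q}$, with signs chosen to match orientations. Call
the result $M_q$. For locally trivial $q$, these manifolds are
$Y_\infty$-equivalent by Proposition \ref{prop.glue}.

We have $H_1(Q)=\Z\oplus H_1(M_0)$, where $\Z$ is generated by the meridian of
$J$. The Mayer--Vietoris sequence gives
\[
H_1(M_q)\cong\big(H_1(X_{\rho^q})/\text{meridian}\big)\oplus H_1(M_0)
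\cong\Z\oplus H_1(M_0).
\]
Every torsion class comes from a torsion class of $H_1(Q)$. So its linking
numbers can be computed inside $Q$, and they agree with those in $M_0$.

Both pieces of $M_q$ are irreducible with incompressible boundary. Thus $M_q$
is Haken, and its JSJ pieces are $X_{\rho^q}$ and $Q$. If
$\pi_1M_q\cong\pi_1M_{q'}$, then $M_q$ and $M_{q'}$ are homeomorphic by
Waldhausen's theorem \cite{Wa}. Their Seifert pieces are then homeomorphic.

Since $l\ge3$, the Seifert fibration of $X_{\rho^q}$ is unique up to isotopy.
The homeomorphism therefore preserves the fiber slope, and it extends to the
fillings \eqref{eq.sum}. Uniqueness of prime decomposition and the
classification of lens spaces give $q'\equiv\pm q^{\pm1}\equiv\pm q\pmod l$.

Finally, take $l$ to be a product of $r$ distinct odd primes with
$2^{r-1}\ge n$. \qed

\begin{proof}[Proof of Corollary \ref{cor.quantum}]
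The integer $4$ is locally trivial modulo $15$. By Proposition \ref{prop.glue}
and \eqref{eq.sum}, the manifolds
\[
L(15,1)\,\#\,L(15,-1)\qquad\text{and}\qquad L(15,4)\,\#\,L(15,-4)
\]
are $Y_\infty$-equivalent. For odd $l$, the $SO(3)$ invariant of $L(l,q)$ at a
primitive $l$th root of unity is nonzero exactly when $q\equiv\pm1\pmod l$
\cite{LL,BBL}. The invariant is multiplicative under connected sum. So it is
nonzero on the first manifold and zero on the second.
\end{proof}

\subsection{Proof of Theorem \ref{thm.GL}}

For a set $X$ of vertices of a trivalent graph, let $\partial X$ be the number
of edges with exactly one end in $X$. Note that
$\partial X\equiv|X|\pmod2$. If $\partial X=3$, we call $X$ and its complement
the \emph{sides} of a \emph{$3$-cut}. The cut is \emph{trivial} if one side is
a single vertex.

A trivalent graph is \emph{prime} if it is $3$-edge-connected, has at least
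four vertices, and has only trivial $3$-cuts. A \emph{chain} is either $\Theta$
or an iterated vertex sum $G_1*\cdots*G_r$ of prime graphs in which $G_{i+1}$
is attached at a surviving vertex of $G_i$.

\smallskip
\emph{Step 1. Chains span $\A_m^{conn}$.}

It suffices to show that the prime graphs generate Vogel's algebra, because any
product of prime graphs can be formed as a chain. We argue by induction on the
number of vertices. Let $G$ be connected and bridgeless, with at least four
vertices, and not prime.

If $G$ has a nontrivial $3$-cut, it is a vertex sum of two smaller graphs.
Otherwise there is a set $X$ with $\partial X=2$. The two edges leaving $X$
start at different vertices, since $G$ has no bridge. If $|X|\ge4$, removing
one of these vertices from $X$ would give a nontrivial $3$-cut. So $|X|=2$, and
$X$ spans a double edge. Let $G'$ be obtained by replacing this bubble by a
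single edge. The $IHX$ relation gives $G=\pm2\,K_4*G'$, where $K_4$ is the
tetrahedron, which is prime. This completes the induction.

\smallskip
\emph{Step 2. A chain $G$ is $3$-edge-connected, and its nontrivial $3$-cuts do
not have three pairwise disjoint sides.}

This is clear for $\Theta$. In a vertex sum of two $3$-edge-connected graphs,
Menger's theorem gives three edge-disjoint paths from any vertex of one summand
to any vertex of the other. So the sum is $3$-edge-connected, and by induction
so is $G$.

Next, two $3$-cuts of $G$, with sides $X$ and $U$, cannot cross. Suppose that
$X\cap U$, $X\setminus U$, $U\setminus X$ and the complement of $X\cup U$ are
all nonempty. The inequalities
\[
\partial(X\cap U)+\partial(X\cup U)\le6,\qquad
\partial(X\setminus U)+\partial(U\setminus X)\le6
\]
force all four terms to equal $3$. Then $|X\cap U|$, $|X\setminus U|$ and $|X|$
are all odd, which is impossible.

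Let $U_i$ be the set of surviving vertices of $G_1,\dots,G_i$, with
$U_0=\emptyset$. Consider any $3$-cut of $G$. For each $i$ it fails to split at
least one of $U_i$ and its complement. Take the least $i\ge1$ for which it does
not split the complement of $U_i$. Then it does not split $U_{i-1}$ either.
Contracting these two sets turns it into a $3$-cut of $G_i$, which is trivial.

Hence each side of a nontrivial $3$-cut of $G$ is some $U_i$ or the complement
of some $U_i$, with $0<i<r$. Any two of these $U_i$ meet, and so do any two of
their complements. The claim follows.

\smallskip
\emph{Step 3. A chain $G$ satisfies $\xi(G)\le1$.}

We use \eqref{eq.neb}. If $G-A$ is connected, the expression in \eqref{eq.neb}
is at most $1$. Suppose that $G-A$ is disconnected. For a component $Z$, let
$d(Z)$ be the number of ends of edges of $A$ that lie in $Z$. Let
$\epsilon(Z)\in\{0,1\}$ be the parity of its first Betti number. Then
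\[
c(G-A)+o(G-A)-|A|=\sum_Z\Big(1+\epsilon(Z)-\tfrac12d(Z)\Big).
\]
By $3$-edge-connectivity, $d(Z)\ge3$. A summand is therefore positive only if
$d(Z)=3$ and $Z$ contains a cycle, and in that case it equals $\frac12$. Three
such components would be pairwise disjoint sides of nontrivial $3$-cuts,
contrary to Step 2. So the sum is at most $1$, which proves the claim.

\smallskip
\emph{Step 4. An ordering of the vertices.}

Let $G$ be a chain with $2m$ vertices. We mark one edge as \emph{special} if
$m$ is even, and none if $m$ is odd. We then order the vertices
$v_1,\dots,v_{2m}$ so that
\begin{equation}\label{eq.odd}
\begin{gathered}
\text{each $v_k$ with $k\ge2$ is joined to $v_1,\dots,v_{k-1}$}\\
\text{by an odd number of non-special edges.}
\end{gathered}
\end{equation}
For $\Theta$ either order works, so let $m\ge2$.

Choose a spanning tree $T$ realizing $\xi(G)$. The $m+1$ edges outside $T$ form
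disjoint paths and cycles. By Step 3 and parity, none of these has odd length
if $m$ is odd, and exactly one does if $m$ is even. In the second case, mark an
edge of that component as special, choosing an end edge if the component is a
path.

Divide the remaining edges outside $T$ into consecutive pairs, and call the
middle vertex of each pair a \emph{center}. A center is a leaf of $T$, and its
other two edges form its pair. Two centers cannot be joined by an edge outside
$T$, since that edge would lie in two pairs. They cannot be joined by an edge
of $T$, since $T$ has more than two vertices. The special edge does not end at
a center.

Deleting the centers from $T$ leaves a tree. List its vertices first, so that
each one after the first is joined to the preceding ones by exactly one edge of
that tree. Then list the centers, each of which is joined to preceding vertices
by three edges. This gives \eqref{eq.odd}.

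\smallskip
\emph{Step 5. Symmetric classes in the Torelli Lie algebra.}

Direct each edge of $G$ from its earlier to its later vertex. Place on it the
tensor
\[
\sum_i(a_i\otimes b_i-b_i\otimes a_i)\quad\text{if it is not special},
\qquad
\sum_i(a_i\otimes b_i+b_i\otimes a_i)\quad\text{if it is special}.
\]
At each vertex, take the exterior product of the three vectors in their cyclic
order. This defines $x_G\in(\Lambda^3H)^{\otimes2m}$. Put
$z_G=\kappa(x_G)\in\G_{2m}\T_g$.

If $m$ is odd, then $z_G$ is $Sp$-invariant. If $m$ is even, letting the tensor
on the special edge range over $S^2H$ defines an equivariant map
$S^2H\to\G_{2m}\T_g$ whose image contains $z_G$. So in both cases $z_G$ lies in
the subspace named in the theorem.

\smallskip
\emph{Step 6. The leading term.}

We evaluate $D_{f,m}(z_G)$ by \eqref{eq.D} and \eqref{eq.C}. The iterated
bracket expands into $2^{2m-1}$ words. For each $k\ge2$, the $k$th factor is
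placed either to the right of the preceding factors, with sign $+$, or to their
left, with sign $-$.

Fix a word and a matching $\pi$ of the half-edges of $G$. The edges of $G$ and
the pairs of $\pi$ together form alternating cycles. By \eqref{eq.lk}, each
pair of $\pi$ forces its earlier leg to carry some $a_i$ and its later leg to
carry $b_i$. Each edge also carries some $a_i$ and $b_i$ with a common index.
So every alternating cycle contributes $0$, $g$ or $-g$, and which of these
occurs does not depend on $g$.

There are at most $3m$ alternating cycles. Equality holds only when $\pi$
matches the two halves of each edge, in which case $G_\pi=G$. For this
matching, the special edge contributes $g$. A non-special edge contributes $g$
if its ends occur in their original order in the word, and $-g$ otherwise.

Placing the $k$th factor on the left reverses its order relative to all
preceding factors, and changes no other relative order. By \eqref{eq.odd}, this
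changes the product of the edge contributions by $-1$, which cancels the sign
in the expansion of the bracket. Thus all $2^{2m-1}$ words have the same
leading term, and
\begin{equation}\label{eq.lead}
D_{f,m}(z_G)=-2^{2m-1}c_m\Big(g^{3m}\,G+\sum_{j<3m}g^{j}\,R_j(G)\Big).
\end{equation}
The elements $R_j(G)\in\A_m$ depend on neither $g$ nor $f$.

By Step 1, choose a basis of the finite dimensional space $\A_m^{conn}$
consisting of chains. By \eqref{eq.lead}, suitable multiples of the vectors
$D_{f,m}(z_G)$ converge to this basis as $g\to\infty$. For large $g$ these
vectors are therefore linearly independent. They lie in $\A_m^{conn}$, so they
span it. \qed

\section{Discussion}\label{sec.dis}

\subsection{Earlier failures of classification}

Several particular families of invariants were known to be incomplete. Jeffrey
\cite{Je} found lens spaces with the same $SU(2)$ quantum invariants, and Funar
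\cite{Fu} found torus bundles that TQFT invariants do not distinguish.
Bar-Natan and Lawrence \cite{BL} showed that the LMO invariant does not
distinguish $L(25,4)$ from $L(25,9)$. Eisermann \cite{Ei} showed that rational
Vassiliev invariants do not distinguish knots in $S^2\times S^1$.

These results concern invariants with values in characteristic zero. They do
not control finite type invariants with torsion values, such as those obtained
from Reidemeister torsion \cite{M3}. Theorem \ref{thm.main} concerns the
surgery relations themselves, and so covers all coefficients. Corollary
\ref{cor.quantum} shows that it does not amount to a coincidence of quantum
invariants.

Two ingredients have precedents. Homology does not see the rotation numbers at
a cancelling pair of fixed points; compare Edmonds and Ewing \cite{EE}. Hempel
\cite{He} used different powers of one periodic map to produce 3-manifold
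groups with the same finite quotients. In our examples the comparison takes
place in the nilpotent quotients of the Torelli group, and the two fixed points
are exchanged at some primes only.

\subsection{Comparison with the results of Morita}

For $m=1$, Theorem \ref{thm.GL} recovers the nontriviality of Morita's core of
the Casson invariant. The core is a secondary class: it is not detected by the
second Johnson homomorphism.

The higher classes behave differently. Kupers and Randal-Williams \cite{KR} and
Naef and Willwacher \cite{NW} proved that, for a surface with one boundary
component, the higher Johnson homomorphisms are stably injective on the
rational graded Torelli Lie algebra outside degree two. Our classes $z_G$ come
from $\T_{g,1}$. So for odd $m\ge3$ and large $g$, the space $\A_m^{conn}$ is a
quotient of the symplectic invariant part of the Johnson image in degree $2m$.

For prime graphs of odd degree, the decomposition in Step 4 into a tree and an
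independent set is a theorem of Payan and Sakarovitch \cite{PS}. Vogel's
algebra is what allows the passage from these graphs to all of $\A_m^{conn}$.

\section{An epilogue}\label{sec.epil}

Theorem \ref{thm.main} does not settle the classification problem for integral
homology spheres. The piece $X_{\rho^q}$ has first homology $\Z\oplus\Z/l$, so
it cannot lie in a homology sphere. Our examples are also never hyperbolic,
because the construction needs a monodromy of finite order. We therefore end
with the following question.

\begin{question}
Are two $Y_\infty$-equivalent 3-manifolds homeomorphic if they are integral
homology spheres, or if they are hyperbolic?
\end{question}

\end{document}
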